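\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\capa}{cap}
\newcommand{\tmix}{t_{\rm mix}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Cutoff for subcritical zero-range processes]{Cutoff for the subcritical phase\\ of the zero-range process on transient graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove cutoff for the zero-range process on large finite graphs, for every jump rate function with a finite positive limit and every subcritical density. The rates need not be monotone, and the underlying doubly stochastic walk need not be reversible. The walk has to satisfy a transience condition and a bound on its relaxation time, both of which hold on tori of dimension at least three, hypercubes and expanders. The mixing time is asymptotic to the product of a mean hitting time of the walk and an explicit function of the density. We also determine the mixing time from every initial configuration. It is the time at which the last macroscopic cluster disappears in a fluid limit.
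\end{abstract}

\maketitle

\section{Introduction}

In the zero-range process of Spitzer \cite{Spitzer}, a site holding $k$ particles sends one of them away at rate $g(k)$, to a destination drawn from a transition matrix $p$. For constant rates this is a closed Jackson network of queues. If $g$ is bounded, a site with many particles takes a long time to empty. If $g$ decreases to its limit slowly enough, there is also a critical density above which a macroscopic cluster is present even in equilibrium \cite{Evans,GSS}.

A basic question is how long the process needs to reach equilibrium when the number $n$ of sites grows and the density tends to $\rho$. For constant rates, the order of the spectral gap was found by Morris \cite{Morris} on the complete graph and the torus, and by Hermon and Salez \cite{HS1} for any doubly stochastic $p$. Much less is known about the mixing time and about cutoff, the abrupt fall of the total variation distance from one to zero. On a segment, the constant rate process is an exclusion process, for which cutoff is proved in \cite{Lacoin,LL}. Rameh \cite{Rameh} treats a class of asymmetric processes with monotone rates on the segment.

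The closest results concern the complete graph. Merle and Salez \cite{MS} prove that for constant rates there is cutoff at time $(\rho+\rho^2/2)n$, and compute the mixing time from any initial configuration. They show that clusters dissolve into a background that stays close to equilibrium, and that mixing is fast once the clusters are gone. Hermon and Salez \cite{HS2} extend this to bounded nondecreasing rates, and Tran \cite{Tran} studies unbounded nondecreasing rates. These proofs use both the mean-field geometry and the monotonicity of $g$. To our knowledge, cutoff for bounded rates has remained open on higher dimensional tori and on expanders, even when the rates are constant. For condensing rates it has remained open even on the complete graph.

In this paper we remove both restrictions. For any rates with $g(k)\to1$, any subcritical density $\rho$, and a class of walks that includes finite range walks on tori of dimension $d\ge3$, hypercubes and expanders, we prove cutoff at time
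\[
t_\odot\int_0^\rho\frac{ds}{1-\Phi(s)}.
\]
Here $\Phi(s)$ is the mean jump rate in equilibrium at density $s$, and $t_\odot$ is the largest mean hitting time of a site for one walker with a uniform starting point.

The main idea is taken from Armend\'ariz, Beltr\'an, Cuesta and Jara \cite{ABCJ}, who obtain a fluid limit on a fixed graph as the number of particles diverges. The slower time scales of that regime are studied in \cite{BJL,BCL,BL}. In \cite[\S3.3]{ABCJ}, the configuration is tested against functions that are harmonic away from the clusters. The drift of such an observable involves only the rates at the clusters, which are close to one, and a maximum principle shows that the other sites stay macroscopically empty. We use this argument on growing graphs, where the background now acts as a reservoir whose density rises as the clusters dissolve.

Two further problems appear on a growing graph. Mass may hide in clusters of intermediate size, a difficulty familiar from the hydrodynamics of condensing processes \cite{St,LS}. Moreover, a law of large numbers has to be turned into convergence in total variation, and no monotone coupling is available. We solve both problems by combining entropy production, as in \cite{GPV}, with a Hardy inequality for the walk.

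The paper has four more sections. In \S\,\ref{setup} we define the dissolution time of a configuration and state the main results, Theorems \ref{main} and \ref{worst}.

In \S\,\ref{static} we describe the laws with small Dirichlet form. We prove local equilibrium in \S\,\ref{loceq}, exclude intermediate clusters in \S\,\ref{clusters}, and bound the entropy in \S\,\ref{entropy}.

The dynamics is studied in \S\,\ref{fluid}. We show in \S\,\ref{absorption} that no new cluster is created, identify the fluid limit in \S\,\ref{clock}, and prove the main theorem in \S\,\ref{proofmain}. The estimate for the last stage of the relaxation is postponed to \S\,\ref{relax}.

\section{Setup and results}\label{setup}

\subsection{The zero-range process}
Write $\N_0=\{0,1,\dots\}$ and fix a rate function such that
\begin{equation}\label{rates}
g(0)=0,\qquad g(k)>0\ \text{ for }k\ge1,\qquad \lim_{k\to\infty}g(k)=1.
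\end{equation}
Let $V$ be a set of $n$ sites and $p$ an irreducible doubly stochastic matrix on $V$. Both depend on $n$, which tends to infinity along some sequence. The process $(\eta_t)$ with $N$ particles lives on $\Omega=\{\eta\in\N_0^V:\sum_x\eta(x)=N\}$ and has generator
\[
\mathcal Lf(\eta)=\sum_{x,y\in V}g(\eta(x))\,p(x,y)\,[f(\eta^{x,y})-f(\eta)],\qquad \eta^{x,y}=\eta-1_x+1_y,
\]
where $1_x$ is the indicator of $x$. We denote its semigroup by $P_t$.

For $\varphi\in[0,1)$, let $\nu_\varphi$ be the probability on $\N_0$ with $\nu_\varphi(k)$ proportional to $\varphi^k/(g(1)\cdots g(k))$. Its mean $R(\varphi)$ is smooth and has positive derivative. The critical density is $\rho_c=R(1-)\in(0,\infty]$, and $\Phi:[0,\rho_c)\to[0,1)$ is the inverse of $R$. It is increasing and locally Lipschitz. We assume that
\begin{equation}\label{density}
\rho_n:=N/n\longrightarrow\rho\in(0,\rho_c).
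\end{equation}
If $g$ is nondecreasing then $\rho_c=\infty$. For the condensing rates $g(k)=1+b/k$, $b>2$, one has $\rho_c=1/(b-2)$, see \cite{GSS}.

Set $\varphi_n=\Phi(\rho_n)$ and $\nu=\nu_{\varphi_n}$. The invariant law $\pi$ is the product measure $\nu^{\otimes V}$ conditioned on $\Omega$. For $\epsilon\in(0,1)$ define
\[
\tmix(\eta,\epsilon)=\inf\{t\ge0:\|P_t(\eta,\cdot)-\pi\|_{\rm TV}\le\epsilon\},\qquad \tmix(\epsilon)=\max_{\eta\in\Omega}\tmix(\eta,\epsilon).
\]

Throughout, $c$ and $C$ are positive constants that depend only on $g$, $\rho$ and the sequence of walks. Subscripts indicate further dependence. All estimates are meant for large $n$.

\subsection{The underlying random walk}
Let $p^s=(p+p^{T})/2$, let $Q_t=e^{t(p^s-I)}$, and let $\lambda$ be the smallest nonzero eigenvalue of $I-p^s$. Put
\[
\omega_n(T)=\max_{x\in V}\int_T^\infty\Big(Q_t(x,x)-\frac1n\Big)dt,\qquad T\ge0.
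\]
Our hypotheses on the walk are
\begin{equation}\label{hyp}
\lim_{T\to\infty}\limsup_{n\to\infty}\omega_n(T)=0\qquad\text{and}\qquad \lim_{n\to\infty}\frac{(\log n)^3}{\lambda n}=0.
\end{equation}
The first is a uniform transience condition, of the kind used in the study of cover times \cite{BHT}. It implies that $\omega_n(0)$ is bounded. Assumptions \eqref{rates}, \eqref{density} and \eqref{hyp} are in force from now on.

Let $\Pi$ be the matrix with all entries $1/n$, and define
\[
Z=\int_0^\infty\big(e^{t(p-I)}-\Pi\big)dt,\qquad G=\big((1+\delta)I-p\big)^{-1},\qquad \delta=n^{-1/4}.
\]
Then $(I-p)Z=I-\Pi$, and the rows and columns of $Z$ sum to zero. If $T_x$ is the hitting time of $x$ for the rate one walk with kernel $p$, then by \cite[Chapter 2]{AF}
\[
t_\odot:=\max_x\frac1n\sum_yE_y[T_x]=n\max_xZ(x,x).
\]
The matrix $G$ is the Green function of the same walk killed at rate $\delta$. In particular $\delta G$ is doubly stochastic and $G(y,x)\le G(x,x)$. The killing only serves to replace $Z$ by a nonnegative kernel, as the next lemma shows.

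\begin{lemma}\label{green}
The entries of $Z$ and $G$ are bounded uniformly in $n$. The entries of $G-Z$ and of $\delta G^2$ tend to zero uniformly.
\end{lemma}

\subsection{Harmonic extension and dissolution time}
For $S\subseteq V$, let $h_S(y)$ be the probability that the killed walk started at $y$ visits $S$. This is the harmonic extension of the function $1$ on $S$. Let
\[
e_S=\big((1+\delta)I-p\big)h_S,\qquad \capa(S)=\sum_xe_S(x).
\]
The function $e_S$ is nonnegative and vanishes off $S$. It gives the killing rates of the trace of the walk on $S$. We have $h_S=Ge_S$, hence $\sum_yh_S(y)=\capa(S)/\delta$ and $\capa(\{x\})=1/G(x,x)$.

We write $\langle u,v\rangle=\sum_xu(x)v(x)$ and treat configurations as row vectors. The potential of $\eta\in\Omega$ is $U_\eta=\eta G/n$. It satisfies
\begin{equation}\label{pairing}
\tfrac1n\langle\eta,h_S\rangle=\langle U_\eta,e_S\rangle.
\end{equation}
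For $\ell\ge0$ put
\begin{equation}\label{mass}
m_\eta(\ell)=\max_{S\subseteq V}\Big\{\tfrac1n\langle\eta,h_S\rangle-\ell\capa(S)\Big\}=\max_{S\subseteq V}\langle U_\eta-\ell,e_S\rangle,
\end{equation}
and set $m_\eta(\ell)=\rho_n$ for $\ell<0$. This function is continuous, piecewise linear and nonincreasing. It starts from $m_\eta(0)=\rho_n$ and reaches zero at $\ell^*_\eta=\max_xU_\eta(x)$.

\begin{definition}
The dissolution time of $\eta\in\Omega$ is $\tau(\eta)=\Theta_\eta(\ell_\eta^*)$, where
\[
\Theta_\eta(\ell)=\int_0^\ell\frac{dv}{1-\Phi(\rho_n-m_\eta(v))},\qquad \ell\in\R.
\]
\end{definition}

Note that $1\le\Theta_\eta'\le C$. In the fluid limit, $m_\eta(\ell)$ is the density still held by the clusters at time $n\Theta_\eta(\ell)$. The slowest configuration is a single cluster.

\begin{lemma}\label{slowest}
With $G_*=\max_xG(x,x)$, we have $\displaystyle\max_{\eta\in\Omega}\tau(\eta)=G_*\int_0^{\rho_n}\frac{ds}{1-\Phi(s)}$.
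\end{lemma}

\begin{proof}
Take $S=\{x\}$ in \eqref{mass}, where $x$ maximizes $U_\eta$. This gives $m_\eta(\ell)\ge(\ell^*_\eta-\ell)/G_*$ on $[0,\ell_\eta^*]$. Since $\ell^*_\eta\le\rho_nG_*$, a change of variables yields the upper bound. Now let $\eta=N1_o$ with $G(o,o)=G_*$, so that $\ell^*_\eta=\rho_nG_*$. From $h_S(o)\le G_*\capa(S)$ we get $\rho_nh_S(o)-\ell\capa(S)\le h_S(o)(\rho_n-\ell/G_*)$. Hence $m_\eta(\ell)=\rho_n-\ell/G_*$ on $[0,\ell^*_\eta]$, and the bound is attained.
\end{proof}

\subsection{The cutoff}
Our main result identifies the mixing time with the dissolution time.

\begin{theorem}\label{main}
Under \eqref{rates}, \eqref{density} and \eqref{hyp}, for every $\epsilon\in(0,1)$,
\[
\lim_{n\to\infty}\ \max_{\eta\in\Omega}\Big|\frac{\tmix(\eta,\epsilon)}{n}-\tau(\eta)\Big|=0.
\]
\end{theorem}

By Lemma \ref{green}, $nG_*=t_\odot+o(n)$, and $G_*\ge1/(1+\delta)$. Lemma \ref{slowest} therefore gives the worst case.

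\begin{theorem}\label{worst}
Under the same assumptions the zero-range process has cutoff: for every $\epsilon\in(0,1)$,
\[
\lim_{n\to\infty}\frac{\tmix(\epsilon)}{t_\odot}=\int_0^\rho\frac{ds}{1-\Phi(s)}.
\]
\end{theorem}

For constant rates, $\Phi(s)=s/(1+s)$ and the integral equals $\rho+\rho^2/2$.

\subsection{Examples}
\emph{Tori.} Let $V=(\Z/L\Z)^d$ with $d\ge3$, and let $p$ come from a fixed finitely supported step law whose support generates the group $\Z^d$. A drift is allowed. The characteristic function satisfies $1-\operatorname{Re}\hat p(\theta)\ge c|\theta|^2$ on $[-\pi,\pi]^d$. Hence $\lambda\ge cL^{-2}$ and $Q_t(x,x)-1/n\le Ct^{-d/2}$, which gives \eqref{hyp}. By dominated convergence,
\[
\frac{t_\odot}{n}=\frac1{L^d}\sum_{k\in V\setminus\{0\}}\frac1{1-\hat p(2\pi k/L)}
\]
tends to the expected number of visits to the origin of the walk on $\Z^d$. For example, the constant rate process driven by the simple random walk in $d=3$ has cutoff at time $1.516\ldots\times(\rho+\rho^2/2)L^3$.

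\emph{Expanders.} If $\lambda\ge c$, then $\omega_n(T)\le e^{-cT}/c$ and \eqref{hyp} holds. For the simple random walk on $d$-regular expanders of diverging girth, $t_\odot/n\to(d-1)/(d-2)$. On the complete graph $t_\odot/n\to1$, and we recover the cutoff of \cite{MS,HS2} at positive density, now without monotonicity.

\emph{Hypercubes.} For the simple random walk on $\{0,1\}^d$ we have $\lambda=2/d$ and $t_\odot/n=\omega_n(0)=2^{-d}\sum_{k\ge1}\binom dk\frac d{2k}\to1$. Since $Q_t(x,x)\ge e^{-t}$, it follows that $\limsup_n\omega_n(T)\le e^{-T}$, so \eqref{hyp} holds.

\begin{remark}
{\rm The theorems do not cover tori of dimension one and two, or densities $\rho\ge\rho_c$. We do not estimate the width of the cutoff window.}
\end{remark}

\section{Estimates based on the Dirichlet form}\label{static}

\subsection{Proof of Lemma \ref{green}}
For $u\in\R^V$ write $\bar u=\frac1n\sum_xu(x)$ and
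\[
\mathcal E(u)=\langle u,(I-p)u\rangle=\frac12\sum_{x,y}p(x,y)(u(x)-u(y))^2.
\]
Transience will be used only through the following Hardy inequality.

\begin{lemma}\label{hardy}
For $u\in\R^V$, $v\in[0,\infty)^V$ and $T\ge0$,
\[
\sum_xv(x)(u(x)-\bar u)^2\le2\big(T\|v\|_\infty+\omega_n(T)\|v\|_1\big)\,\mathcal E(u).
\]
\end{lemma}

\begin{proof}
Expand $u-\bar u$ in orthonormal eigenvectors $\psi_i$ of $I-p^s$, with eigenvalues $\lambda_i>0$. Since $(1-e^{-a})^2\le a$, we have $\|u-Q_Tu\|_2^2\le T\mathcal E(u)$. By the Cauchy--Schwarz inequality,
\[
(Q_Tu(x)-\bar u)^2\le\mathcal E(u)\sum_i\lambda_i^{-1}e^{-2T\lambda_i}\psi_i(x)^2\le\omega_n(T)\,\mathcal E(u).
\]
Now write $u-\bar u=(u-Q_Tu)+(Q_Tu-\bar u)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{green}]
The column $z=Z(\cdot,x)$ has mean zero and $\mathcal E(z)=z(x)$. Lemma \ref{hardy} with $T=0$ gives $z(y)^2\le2\omega_n(0)z(x)$ for all $y$. Hence $Z$ is bounded and
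\begin{equation}\label{energyZ}
\mathcal E(Z(\cdot,x))\le C.
\end{equation}
The identity $G-Z=\Pi/\delta-\delta GZ$ shows that $G$ is bounded too. The probability vector $v=\delta G(y,\cdot)$ thus has $\|v\|_\infty\le C\delta$. By Jensen's inequality and Lemma \ref{hardy}, $|\delta GZ(y,x)|^2\le C(T\delta+\omega_n(T))$ for every $T$. So the entries of $\delta GZ$ tend to zero uniformly. The same follows for $G-Z$, and for $\delta G^2=\delta GZ+\delta G(G-Z)$.
\end{proof}

\subsection{Local equilibrium}\label{loceq}
Let $\Omega^-$ be the set of configurations with $N-1$ particles. For a measure $\mu$ on $\Omega$ and $\xi\in\Omega^-$, define $\sigma_\xi(x)=\sqrt{g(\xi(x)+1)\,\mu(\xi+1_x)}$. For any function $F$ on $\Omega^-$,
\begin{equation}\label{palm}
\sum_\xi F(\xi)\,\sigma_\xi(x)^2=E_\mu\big[g(\eta(x))F(\eta-1_x)\big].
\end{equation}
Put
\[
D(\mu)=\sum_\xi\mathcal E(\sigma_\xi),\qquad \bar D(\mu)=\frac1{2n}\sum_\xi\sum_{x,y}\big(\sigma_\xi(x)-\sigma_\xi(y)\big)^2.
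\]
Since $g(\xi(x)+1)\pi(\xi+1_x)$ does not depend on $x$, we have, with $f=\sqrt{\mu/\pi}$,
\begin{equation}\label{forms}
D(\mu)=-E_\pi[f\mathcal Lf],\qquad \bar D(\mu)=\frac1{2n}E_\pi\Big[\sum_{x,y}g(\eta(x))\big(f(\eta^{x,y})-f(\eta)\big)^2\Big].
\end{equation}
The Poincar\'e inequality for the walk, applied to each $\sigma_\xi$, gives the comparison of Hermon and Salez \cite{HS1}:
\begin{equation}\label{compare}
\bar D(\mu)\le D(\mu)/\lambda.
\end{equation}
In the rest of this section $\mu$ is an arbitrary probability on $\Omega$.

Fix $r\in(\Phi(\rho),1)$. Since $\nu(k+1)/\nu(k)=\varphi_n/g(k+1)$, the measure $w=\nu$ satisfies
\begin{equation}\label{geom}
w(k+1)\ge c\,w(k),\qquad w(k+j)\le Cr^jw(k),\qquad j,k\in\N_0.
\end{equation}
Similarly, $\nu_\varphi(k)\le Cr^k$ for all $\varphi\le\Phi(\rho)$.

For $\psi:\N_0\to\R$, extended by $\psi(-1)=0$, let
\[
\bar\psi(\eta)=\frac1n\sum_x\psi(\eta(x)),\qquad W_\psi(\eta)=\frac1n\sum_xg(\eta(x))\psi(\eta(x)-1)-\bar g(\eta)\bar\psi(\eta).
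\]
Let $\alpha_j(\eta)$ be the fraction of sites with exactly $j$ particles.

\begin{lemma}\label{stein}
\begin{itemize}
\item[a)] If $\psi$ is bounded, then $E_\mu[W_\psi^2]\le C\|\psi\|_\infty^2(\bar D(\mu)+1)/n$.
\item[b)] If $\mu$ is supported on $\{\max_x\eta(x)\le k\}$, $k\ge1$, then
\[
E_\mu\big[(\bar g-\varphi_n)^2+(\alpha_0-\nu(0))^2+(\alpha_1-\nu(1))^2\big]\le C\,\frac{k\bar D(\mu)+1}{n}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $|\psi(j)|\le C(1+j)$ and that $\frac1n\sum_x[\psi(\eta(x))^2+\psi(\eta(x)-1)^2]\le B$ on the support of $\mu$. Let $F$ be a function on $\Omega\cup\Omega^-$ with $|F|\le C$ and $|F(\eta-1_x)-F(\eta)|\le C/n$. Consider
\[
J=\frac1{n^2}\sum_\xi F(\xi)\sum_{x,y}\psi(\xi(x))\big(\sigma_\xi(x)^2-\sigma_\xi(y)^2\big).
\]
By \eqref{palm}, and since $|\bar\psi(\eta-1_x)-\bar\psi(\eta)|\le C(1+\eta(x))/n$,
\[
J=E_\mu\Big[\frac1n\sum_xg(\eta(x))F(\eta-1_x)\big\{\psi(\eta(x)-1)-\bar\psi(\eta-1_x)\big\}\Big]=E_\mu[FW_\psi]+O(1/n).
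\]
On the other hand, factor the difference of squares in $J$, and apply the Cauchy--Schwarz inequality and then \eqref{palm}. We obtain
\begin{equation}\label{parts}
E_\mu[FW_\psi]\le C\Big(\frac{B\bar D(\mu)}n\Big)^{1/2}\Big(E_\mu[F^2]+\frac1{n^2}\Big)^{1/2}+\frac Cn.
\end{equation}
For a), normalize $\|\psi\|_\infty=1$ and take $F=W_\psi$, $B=2$.

For b) we use Stein's equation for $\nu$. If $u$ has mean zero under $\nu$, then
\[
\psi(j)=\frac1{\varphi_n\nu(j)}\sum_{i>j}u(i)\nu(i)\qquad\text{solves}\qquad g(j)\psi(j-1)-\varphi_n\psi(j)=u(j).
\]
Averaging over the sites gives
\begin{equation}\label{steineq}
\frac1n\sum_xu(\eta(x))=W_\psi+(\bar g-\varphi_n)\bar\psi.
\end{equation}
Take first $u(j)=j-\rho_n$, for which the left side vanishes on $\Omega$. By \eqref{geom}, $\psi(j)\le C(1+j)$. Moreover $\psi\ge c$, because the sum defining $\psi(j)$ is at least $\nu(j+1)$ if $j\ge\rho_n$, and equals $\sum_{i\le j}(\rho_n-i)\nu(i)\ge\rho_n\nu(0)$ otherwise. With $F=\varphi_n-\bar g$ we thus have $FW_\psi=F^2\bar\psi\ge cF^2$. Now \eqref{parts} with $B=Ck$ bounds $E_\mu[F^2]$ as claimed. Finally, take $u=1_{\{j\}}-\nu(j)$ with $j=0,1$. Then $\psi$ is bounded, and the other two bounds follow from \eqref{steineq} and a).
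\end{proof}

Let $\mathcal G_k$ be the set of $\eta\in\Omega$ for which there is $\varphi\in[0,\Phi(\rho)]$ with
\[
|\bar g(\eta)-\varphi|\le r^k\qquad\text{and}\qquad|\alpha_j(\eta)-\nu_\varphi(j)|\le r^k,\quad 0\le j\le k.
\]

\begin{lemma}\label{good}
For each $k\ge1$, $\mu(\mathcal G_k^c)\le C_k(\bar D(\mu)+1)/n$.
\end{lemma}

\begin{proof}
For $\psi=1_{\{j\}}$ we have $W_\psi=g(j+1)\alpha_{j+1}-\bar g\alpha_j=:W_j$. By Lemma \ref{stein}\,a) and Chebyshev's inequality, it suffices to find $J$ such that, for $n\ge J$, the condition $\max_{j\le J}|W_j(\eta)|\le1/J$ implies $\eta\in\mathcal G_k$.

If there is no such $J$, we get configurations outside $\mathcal G_k$ with $n\to\infty$ and $W_j\to0$ for every $j$. Their empirical laws $(\alpha_j)$ have means $\rho_n$. Along a subsequence they converge to a probability $\alpha$ of mean at most $\rho$, and $\bar g$ converges to some $\varphi$. Then $g(j+1)\alpha_{j+1}=\varphi\alpha_j$ for all $j$. Summability forces $\varphi\le1$, and $\varphi=1$ would give $\alpha$ the mean $\rho_c$. Hence $\alpha=\nu_\varphi$ with $\varphi\le\Phi(\rho)$. The configurations therefore eventually lie in $\mathcal G_k$, a contradiction.
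\end{proof}

Denote by
\[
M_{a,b}(\eta)=\frac1n\sum_x\eta(x)\one\{a\le\eta(x)<b\}
\]
the density carried by sites with occupation in $[a,b)$. On $\mathcal G_k$ we have $|M_{0,k}-R(\varphi)|\le Ck^2r^k$, and so
\begin{equation}\label{replace}
|\bar g-\Phi(M_{0,k})|\le Ck^2r^k\qquad\text{on }\mathcal G_k.
\end{equation}

\subsection{Size of the clusters}\label{clusters}
A large cluster emits at a rate close to $1$, while the mean rate is at most about $\Phi(\rho)<1$. By transience, this difference has a cost in $D(\mu)$. Fix $\kappa>0$ with $(1+\kappa)(\Phi(\rho)+\kappa)\le1-2\kappa$, and set $\theta=\kappa/2$. Fix $k_0$ such that $r^{k_0}\le\kappa$ and
\[
e^{-\theta}g(j)\ge1-\kappa,\qquad (j-1)g(j)\ge(1-\kappa)j,\qquad j\ge k_0.
\]
Thus $(1+\kappa)\bar g\le1-2\kappa$ on $\mathcal G_k$ for $k\ge k_0$. Finally put
\[
K=\lceil2\theta^{-1}\log n\rceil,\qquad \Omega_K=\{\eta\in\Omega:\max_x\eta(x)\le K\}.
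\]

\begin{lemma}\label{size}
\begin{itemize}
\item[a)] $\mu(\Omega_K^c)\le C(D(\mu)+1/n)$.
\item[b)] For $k\ge k_0$, $\epsilon>0$ and $T\ge0$,
\[
E_\mu[M_{k,\epsilon n}]\le Ckr^k+C(T\epsilon+\omega_n(T))D(\mu)+C_k(\bar D(\mu)+1)/n.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $v:\Omega^-\times V\to[0,a]$ satisfy $|v|(\xi):=\sum_xv(\xi,x)\le b$ for all $\xi$. We have
\[
\sigma_\xi(x)^2\le\frac{1+\kappa}n\sum_y\sigma_\xi(y)^2+(1+\kappa^{-1})(\sigma_\xi(x)-\bar\sigma_\xi)^2.
\]
Multiply by $v(\xi,x)$ and sum. By \eqref{palm} and Lemma \ref{hardy},
\begin{equation}\label{flux}
E_\mu\sum_xg(\eta(x))v(\eta-1_x,x)\le\frac{1+\kappa}nE_\mu\sum_yg(\eta(y))|v|(\eta-1_y)+C(Ta+\omega_n(T)b)D(\mu).
\end{equation}

For a), let $\Sigma(\eta)=\sum_xe^{\theta\eta(x)}$ and $\Xi=\Sigma/(n^2+\Sigma)$. Both increase with $\eta$. Take $v(\xi,x)=e^{\theta\xi(x)}/(n^2+\Sigma(\xi))$, so that $|v|=\Xi\le1$, and take $T=0$. The left side of \eqref{flux} is at least $(1-\kappa)E_\mu[\Xi]-C/n$. The right side is at most
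\[
(1+\kappa)E_\mu[\bar g\,\Xi]+CD(\mu)\le(1-2\kappa)E_\mu[\Xi]+C\mu(\mathcal G_{k_0}^c)+CD(\mu).
\]
By Lemma \ref{good}, \eqref{compare} and \eqref{hyp}, it follows that $E_\mu[\Xi]\le C(D(\mu)+1/n)$. Since $\Xi\ge1/2$ outside $\Omega_K$, this proves a).

For b), take $v(\xi,x)=\xi(x)\one\{k\le\xi(x)<\epsilon n\}/n$, so that $a=\epsilon$ and $b=\rho_n$. The left side of \eqref{flux} is at least $E_\mu[(1-\kappa)M_{k,\epsilon n}-k\alpha_k]$. Since $|v|(\eta-1_y)\le M_{k,\epsilon n}(\eta)+\eta(y)/n$, the first term on the right is at most $(1+\kappa)E_\mu[\bar gM_{k,\epsilon n}]+C/n$. On $\mathcal G_k$ we have $(1+\kappa)\bar g\le1-2\kappa$ and $\alpha_k\le Cr^k$. Lemma \ref{good} takes care of the complement.
\end{proof}

\subsection{Entropy}\label{entropy}
We need three inequalities for a single site. Write $\nabla f(j)=f(j+1)-f(j)$ and $\Ent_w(f^2)=w(f^2\log f^2)-w(f^2)\log w(f^2)$.

\begin{lemma}\label{onesite}
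Let $w$ be a probability on $\N_0$ satisfying \eqref{geom}. For bounded $f\ge0$,
\begin{equation}\label{PLS}
\Var_w(f)\le C\sum_jw(j)(\nabla f(j))^2,\qquad \Ent_w(f^2)\le C\sum_j(1+j)w(j)(\nabla f(j))^2.
\end{equation}
If $w(f^2)=1$, then for every $k\ge1$,
\begin{equation}\label{truncLS}
\Ent_w(f^2)\le Ck\sum_jw(j)(\nabla f(j))^2+C\sum_{j>k}j\,w(j)f(j)^2.
\end{equation}
\end{lemma}

\begin{proof}
Fix $s\in(r,1)$. By the Cauchy--Schwarz inequality, $(f(i)-f(0))^2\le C\sum_{j<i}s^{j-i}(\nabla f(j))^2$. Summing with \eqref{geom} gives, for $a\in\{0,1\}$,
\begin{equation}\label{hardy1}
\sum_i(1+i)^aw(i)(f(i)-f(0))^2\le C\sum_j(1+j)^aw(j)(\nabla f(j))^2.
\end{equation}
This proves the variance bound. For the rest we may assume $w(f^2)=1$. Then $|f(0)-1|\le\|f-f(0)\|_{L^2(w)}$, so \eqref{hardy1} also holds with $1$ in place of $f(0)$. The elementary inequality $u^2\log u^2-u^2+1\le C(u-1)^2(1+\log^+u)$, $u\ge0$, gives
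\[
\Ent_w(f^2)\le C\sum_jw(j)(f(j)-1)^2\big(1+\log^+f(j)\big).
\]
As $f(j)^2\le1/w(j)$, we have $\log^+f(j)\le C(1+j)$, and the second bound in \eqref{PLS} follows. For \eqref{truncLS}, use $(f(j)-1)^2\log^+f(j)\le Cjf(j)^2$ when $j>k$.
\end{proof}

Let $H(\mu)=E_\mu[\log(\mu/\pi)]$. The next proof reveals the sites one at a time, as in the martingale method of Lu and Yau \cite{LY}.

\begin{lemma}\label{ent}
For every $k\ge1$,
\[
H(\mu)\le Ck\Big(\bar D(\mu)+nE_\mu[(\bar g-\varphi_n)^2]+\log n\Big)+CnE_\mu[M_{k+1,\infty}].
\]
\end{lemma}

\begin{proof}
Since $\pi\ge\nu^{\otimes V}$ on $\Omega$, it is enough to bound the entropy relative to $\nu^{\otimes V}$. Order the sites as $x_1,\dots,x_n$. By the chain rule, this entropy is $\sum_iE_\mu[\Ent_\nu(q_i/\nu)]$, where $q_i$ is the law of $\eta(x_i)$ given $\eta(x_1),\dots,\eta(x_{i-1})$.

For two finite measures on configurations, let $d_i$ be the $\ell^2$ distance between the square roots of their marginals on $\{x_1,\dots,x_i\}$. Let $\mu_x$ be the measure $\xi\mapsto\sigma_\xi(x)^2$. For $f=\sqrt{q_i/\nu}$ we have
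\[
\varphi_n\,\nu(j)(\nabla f(j))^2=\Big(\sqrt{g(j+1)q_i(j+1)}-\sqrt{\varphi_nq_i(j)}\Big)^2.
\]
Hence \eqref{truncLS} yields
\[
H(\mu)\le Ck\sum_{i=1}^nd_i(\mu_{x_i},\varphi_n\mu)^2+CnE_\mu[M_{k+1,\infty}].
\]
The term $i=n$ of the sum is bounded by a constant. For $i<n$, let $\bar g_i$ be the average of $g(\eta(x_j))$ over $j>i$. By \eqref{palm}, the measures $\bar g_i\mu$ and $\frac1{n-i}\sum_{j>i}\mu_{x_j}$ have the same marginal on $\{x_1,\dots,x_i\}$. The squared Hellinger distance is convex, and it decreases when taking marginals. With the triangle inequality, this gives
\[
d_i(\mu_{x_i},\varphi_n\mu)^2\le\frac2{n-i}\sum_{j>i}\sum_\xi\big(\sigma_\xi(x_i)-\sigma_\xi(x_j)\big)^2+\frac2{\varphi_n}E_\mu[(\bar g_i-\varphi_n)^2].
\]
Now average over all orderings. The first term becomes $4\bar D(\mu)/(n-1)$. The second becomes at most $CE_\mu[(\bar g-\varphi_n)^2]+C/(n-i)$, because $\bar g_i$ is the mean of a sample of size $n-i$ drawn without replacement. Summing over $i$ completes the proof.
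\end{proof}

Once the entropy is subextensive, the remaining relaxation is short. We prove this in \S\,\ref{relax}.

\begin{proposition}\label{fast}
If $\mu=\mu^n$ satisfies $H(\mu)=o(n)$, then $\|\mu P_{an}-\pi\|_{\rm TV}\to0$ for every $a>0$.
\end{proposition}

\section{Fluid limit for the clusters}\label{fluid}

Fix $t_0>0$ and an arbitrary sequence of initial configurations $\eta_0\in\Omega$. We write $m$, $\Theta$, $\ell^*$, $\tau$ for the quantities associated with $\eta_0$, and $\mu_t$ for the law of $\eta_{nt}$. The symbol $o_P(1)$ denotes terms that tend to zero in probability, uniformly over sites and over times in $[0,t_0]$.

\subsection{Evolution of the potential}
For any initial law, $\frac d{ds}H(\mu P_s)\le-2D(\mu P_s)$, see \cite[Appendix 1, \S9]{KL}. Also $H(\mu)\le Cn$, since $\pi(\eta)\ge\nu^{\otimes V}(\eta)\ge e^{-Cn}$. Therefore, by \eqref{compare} and \eqref{hyp},
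\begin{equation}\label{production}
\int_0^{t_0}D(\mu_t)\,dt\le C,\qquad \frac1n\int_0^{t_0}\bar D(\mu_t)\,dt\longrightarrow0.
\end{equation}
Let $\mathcal R_{k,\epsilon}=|\bar g-\Phi(M_{0,k})|+M_{k,\epsilon n}$. Lemmas \ref{good} and \ref{size}\,b), with \eqref{replace} and \eqref{production}, give for $k\ge k_0$
\begin{equation}\label{error}
\limsup_{\epsilon\to0}\limsup_{n\to\infty}\int_0^{t_0}E_{\mu_t}[\mathcal R_{k,\epsilon}]\,dt\le Ct_0k^2r^k.
\end{equation}
Here we let $T\to\infty$ after $\epsilon\to0$.

Define $U_t=U_{\eta_{nt}}$ and
\[
\ell_t=\int_0^t\big(1-\bar g(\eta_{ns})\big)ds,\qquad B_t(x)=\int_0^t\big(g(\eta_{ns}(x))-1\big)ds.
\]
The functions $\ell$ and $B(x)$ are Lipschitz, uniformly in $n$ and $x$. Since $\bar g\le1$ on $\mathcal G_{k_0}$, Lemma \ref{good} and \eqref{production} imply
\begin{equation}\label{increasing}
\ell_t-\ell_s\ge-o_P(1),\qquad s\le t.
\end{equation}

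\begin{lemma}\label{mart}
With probability tending to one, for all $x\in V$ and $t\le t_0$,
\begin{equation}\label{balance}
\Big|\frac{\eta_{nt}(x)-\eta_0(x)}n+B_t(x)-\sum_yB_t(y)p(y,x)\Big|\le n^{-1/3}.
\end{equation}
Moreover,
\begin{equation}\label{potential}
U_t(x)=U_0(x)-\ell_t-B_t(x)+o_P(1).
\end{equation}
\end{lemma}

\begin{proof}
As $p$ is doubly stochastic, $X_t=\eta_{nt}-\eta_0+nB_t(I-p)$ is a vector of martingales. The average of $B_t$ over the sites is $-\ell_t$, so
\[
X_tZ=\eta_{nt}Z-\eta_0Z+n(B_t+\ell_t).
\]
The coordinates of $X$ and $XZ$ have bounded jumps. Their predictable quadratic variations at time $t_0$ are at most $Cnt_0$. For $(XZ)(x)$ this follows from \eqref{energyZ}, because the quadratic variation grows at rate at most $2n\,(\sup g)\,\mathcal E(Z(\cdot,x))$.

A martingale started at zero, with jumps bounded by $a$ and predictable quadratic variation bounded by $v$, exceeds $u$ in absolute value with probability at most $2\exp\{-u^2/(2v+2au)\}$, see \cite[Lemma 2.1]{vdG}. By a union bound, all $2n$ coordinates stay below $n^{2/3}$ with probability tending to one. This gives \eqref{balance}. It also gives \eqref{potential}, since $U_\eta=\eta Z/n+o(1)$ by Lemma \ref{green}.
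\end{proof}

\subsection{Absorption}\label{absorption}
The rate $g$ may exceed one. A maximum principle shows that no site can keep emitting faster than a cluster does, and hence that no new cluster forms. This is the counterpart of the absorption property in \cite[\S3.3]{ABCJ}.

\begin{lemma}\label{maxprin}
We have $B_t(x)-B_s(x)\le o_P(1)$ for $s\le t$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$, work on the event in \eqref{balance}, and define
\[
b(x)=\max_{0\le s\le t\le t_0}\big\{B_t(x)-B_s(x)-\epsilon(t-s)\big\}\ge0.
\]
Suppose that $b(x)>0$ and let $s<t$ attain the maximum. Then $g(\eta_{ns}(x))\ge1+\epsilon$, since otherwise a slightly larger $s$ would give a larger value. By \eqref{rates}, $\eta_{ns}(x)\le C_\epsilon$. Subtracting \eqref{balance} at times $s$ and $t$, and using $\eta_{nt}(x)\ge0$, we obtain
\[
b(x)\le\sum_yb(y)p(y,x)+3n^{-1/3}.
\]
This is trivially true if $b(x)=0$. Hence $b\,((1+\delta)I-p)\le\delta b+3n^{-1/3}$, and multiplying by $G$ on the right gives
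\begin{equation}\label{sub}
b\le\delta\,bG+3n^{-1/3}/\delta=\delta\,bG+o(1).
\end{equation}

By \eqref{potential}, \eqref{increasing} and $U_t\ge0$, we have $b(y)\le\sup_{s\le t_0}U_s(y)+o_P(1)$. By \eqref{potential} again, $|U_s(y)-U_{s'}(y)|\le C|s-s'|+o_P(1)$. Therefore
\[
b(y)\le\sum_{0\le i\le t_0/\epsilon}U_{i\epsilon}(y)+C\epsilon+o_P(1).
\]
Insert this in the right side of \eqref{sub}. Each $\delta U_sG=\eta_{ns}\,\delta G^2/n$ is uniformly $o(1)$ by Lemma \ref{green}, and the columns of $\delta G$ sum to one. Thus $\max_xb(x)\le C\epsilon+o_P(1)$. Since $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{linear}
Fix $\epsilon,\beta>0$. With probability tending to one, for all $t\le t_0$ and $x\in V$,
\begin{align}
U_t(x)&\ge U_0(x)-\ell_t-\beta,\label{low}\\
U_t(x)&\le U_0(x)-\ell_t+\beta\qquad\text{if }\eta_{nt}(x)\ge\epsilon n.\label{up}
\end{align}
\end{lemma}

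\begin{proof}
The first bound follows from \eqref{potential} and Lemma \ref{maxprin}. For the second, let $\eta_{nt}(x)\ge\epsilon n$. Suppose that $x$ held at most $\sqrt n$ particles at some time $ns'\le nt$, and let $s$ be the supremum of such $s'$. Then $\eta_{ns}(x)\le\sqrt n+1$, and $B_t(x)-B_s(x)=o(1)$ by \eqref{rates}. Now \eqref{balance} and Lemma \ref{maxprin} give
\[
\epsilon\le\frac{\eta_{nt}(x)}n\le\sum_y\big(B_t(y)-B_s(y)\big)p(y,x)+o(1)\le o_P(1).
\]
So, with probability tending to one, every such site $x$ held more than $\sqrt n$ particles throughout $[0,nt]$. Then $B_t(x)=o(1)$, and \eqref{up} follows from \eqref{potential}.
\end{proof}

\subsection{The time change}\label{clock}
We now pair these bounds with $e_S$. In view of \eqref{pairing}, this amounts to testing the configuration against harmonic extensions.

\begin{proposition}\label{fluidlimit}
We have $\Theta(\ell_t)=t+o_P(1)$. For fixed $\epsilon,\beta>0$, with probability tending to one,
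\begin{equation}\label{massup}
M_{\epsilon n,\infty}(\eta_{nt})\le m(\ell_t-\beta),\qquad t\le t_0.
\end{equation}
\end{proposition}

\begin{proof}
Work on the event where Lemma \ref{linear} holds and $\ell_t\ge-\beta/2$ for all $t\le t_0$. Its probability tends to one, by \eqref{increasing}. Let $S=\{x:\eta_{nt}(x)\ge\epsilon n\}$. By \eqref{pairing} and \eqref{up},
\[
M_{\epsilon n,\infty}(\eta_{nt})\le\tfrac1n\langle\eta_{nt},h_S\rangle=\langle U_t,e_S\rangle\le\langle U_0-\ell_t+\beta,e_S\rangle.
\]
This proves \eqref{massup} when $\ell_t\ge\beta$. Otherwise its right side is $\rho_n$ and there is nothing to prove.

Next let $S$ attain the maximum in the definition of $m(\ell_t+\beta)$. Since $m\ge0$, we have $\capa(S)\le2\rho_n/\beta$. By \eqref{low} and \eqref{pairing}, for fixed $k\ge k_0$,
\begin{equation}\label{masslow}
m(\ell_t+\beta)\le\tfrac1n\langle\eta_{nt},h_S\rangle\le M_{k,\infty}(\eta_{nt})+\frac{k\capa(S)}{n\delta}=M_{k,\infty}(\eta_{nt})+o(1).
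\end{equation}

Recall that $M_{0,k}+M_{k,\epsilon n}+M_{\epsilon n,\infty}=\rho_n$, that $\dot\ell_t=1-\bar g(\eta_{nt})$, and that $1/\Theta'=1-\Phi(\rho_n-m)$. Since $\Phi$ is increasing and Lipschitz, \eqref{massup} and \eqref{masslow} yield, for almost every $t\le t_0$,
\[
\frac1{\Theta'(\ell_t+\beta)}-\mathcal R_{k,\epsilon}(\eta_{nt})-o(1)\le\dot\ell_t\le\frac1{\Theta'(\ell_t-\beta)}+C\mathcal R_{k,\epsilon}(\eta_{nt}).
\]
Multiply the first inequality by $\Theta'(\ell_t+\beta)$ and the second by $\Theta'(\ell_t-\beta)$, and integrate. Using $1\le\Theta'\le C$, we find
\[
\sup_{t\le t_0}|\Theta(\ell_t)-t|\le C\beta+C\int_0^{t_0}\mathcal R_{k,\epsilon}(\eta_{nt})\,dt+o(1).
\]
The left side does not depend on $\beta$, $k$ or $\epsilon$. By \eqref{error}, it tends to zero in probability.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
Fix $a>0$. The sequence $\eta_0$ is arbitrary and the distance to $\pi$ decreases in time. It therefore suffices to show that this distance tends to one at time $n(\tau-a)$, along those $n$ for which $\tau\ge a$, and to zero at time $n(\tau+3a)$. By Lemmas \ref{green} and \ref{slowest}, $\tau$ is bounded, so we may choose $t_0\ge\tau+2a$ for all $n$.

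Let $t=\tau-a$. By Proposition \ref{fluidlimit}, $\ell^*-\ell_t\ge2ca$ with probability tending to one, for a suitable constant $c$. Then \eqref{low} gives $\max_xU_t(x)\ge ca$. Since the columns of $G$ sum to $1/\delta$, it follows that $\max_x\eta_{nt}(x)\ge ca\delta n>K$. Thus $\mu_t(\Omega_K)\to0$. On the other hand, $D(\pi)=0$, so $\pi(\Omega_K)\to1$ by Lemma \ref{size}\,a). This proves the lower bound.

For $t\in[\tau+a,\tau+2a]$, Proposition \ref{fluidlimit} gives $\ell_t\ge\ell^*+ca$ with probability tending to one. As $m$ vanishes beyond $\ell^*$, \eqref{massup} shows that $E_{\mu_t}[M_{\epsilon n,\infty}]\to0$, uniformly on this interval, for each $\epsilon>0$. Both $(\bar g-\varphi_n)^2$ and $M_{k+1,\infty}$ are at most $C(\mathcal R_{k,\epsilon}+M_{\epsilon n,\infty})$. Since $H(\mu_t)$ is nonincreasing, Lemma \ref{ent} yields
\[
\frac anH(\mu_{\tau+2a})\le Ck\int_{\tau+a}^{\tau+2a}\Big(\frac{\bar D(\mu_t)+\log n}n+E_{\mu_t}\big[\mathcal R_{k,\epsilon}+M_{\epsilon n,\infty}\big]\Big)dt.
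\]
Let $n\to\infty$ and then $\epsilon\to0$. By \eqref{production} and \eqref{error}, the limit superior of the left side is at most $Ct_0k^3r^k$. Letting $k\to\infty$ we get $H(\mu_{\tau+2a})=o(n)$. Proposition \ref{fast} now shows that $\|\mu_{\tau+3a}-\pi\|_{\rm TV}\to0$. \qed

\section{Relaxation from low entropy}\label{relax}

It remains to prove Proposition \ref{fast}. We first bound the Dirichlet form of laws with small support. We then show that a law with very small Dirichlet form is close to $\pi$.

\subsection{Laws with small support}

\begin{lemma}\label{cond}
There is $c_0>0$ such that, if $D(\mu)\le c_0$, then $\mu(\Omega_K)\ge1/2$ and $\mu'=\mu(\cdot\,|\,\Omega_K)$ satisfies $\bar D(\mu')\le C(D(\mu)/\lambda+1/n)$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{size}\,a). When $\mu$ is replaced by $\mu\one_{\Omega_K}$, a term of $\bar D$ can increase only if, up to exchanging $x$ and $y$, we have $\xi+1_x\in\Omega_K$ and $\xi+1_y\notin\Omega_K$. The new term is then
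\[
\sigma_\xi(x)^2\le2(\sigma_\xi(x)-\sigma_\xi(y))^2+2\sigma_\xi(y)^2,
\]
and $y$ is the only site of $\xi+1_y$ with more than $K$ particles. Summing, we get $\bar D(\mu\one_{\Omega_K})\le2\bar D(\mu)+C\mu(\Omega_K^c)$. Now use \eqref{compare}, Lemma \ref{size}\,a) and $\lambda\le2$.
\end{proof}

\begin{lemma}\label{profile}
There is $C_1$ such that, if $y\ge C_1K^2$ and $\pi(\operatorname{supp}\mu)\le e^{-y}$, then
\[
D(\mu)\ge\Lambda(y):=c\min\{1,\lambda y/K^2\}.
\]
\end{lemma}

\begin{proof}
We may assume $D(\mu)\le c_0$. By Jensen's inequality, $H(\mu')\ge y$. Apply Lemmas \ref{ent} and \ref{stein}\,b) to $\mu'$ with $k=K$, and then Lemma \ref{cond}:
\[
y\le CK\big(K\bar D(\mu')+\log n\big)\le CK^2\big(D(\mu)/\lambda+1\big).
\]
The claim follows when $C_1$ is twice the last constant.
\end{proof}

\subsection{Laws with small Dirichlet form}

\begin{lemma}\label{rigid}
If $\mu=\mu^n$ satisfies $KD(\mu)/\lambda\to0$, then $\|\mu-\pi\|_{\rm TV}\to0$.
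\end{lemma}

\begin{proof}
By Lemmas \ref{size}\,a) and \ref{cond}, we may replace $\mu$ by $\mu'$. So assume that $\mu$ is supported on $\Omega_K$ and that $K\bar D\to0$, where $\bar D=\bar D(\mu)$. Let $f=\sqrt{\mu/\pi}$. Since $E_\pi[f^2]=1$, it suffices to prove that $\Var_\pi(f)\to0$.

We use the sites with at most one particle as a reservoir that absorbs the conservation law. A similar extraction of Bernoulli variables is used for local limit theorems in \cite{DM}.

\smallskip
\emph{Step 1: comparison with a product measure.} Put $\zeta(x)=(\eta(x)-1)^+$. The numbers of sites of $\eta\in\Omega$ with zero particles and with one particle are functions of $\zeta$:
\[
N_0=n-N+\sum_x\zeta(x),\qquad N_1=\#\{x:\zeta(x)=0\}-N_0.
\]
These formulas define $N_0$ and $N_1$ on all of $\N_0^V$, and $\zeta$ comes from some $\eta\in\Omega$ exactly when both are nonnegative. Under $\pi$, given $\zeta$, the $N_1$ singly occupied sites form a uniform subset of $\{x:\zeta(x)=0\}$.

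Let $w$ be the law of $(j-1)^+$ when $j$ has law $\nu$. It satisfies \eqref{geom}. The law of $\zeta$ under $\pi$ has density
\[
\vartheta(\zeta)=\frac1{\nu^{\otimes V}(\Omega)}\binom{N_0+N_1}{N_0}q^{N_0}(1-q)^{N_1},\qquad q=\frac{\nu(0)}{\nu(0)+\nu(1)},
\]
with respect to $\mathbf w=w^{\otimes V}$. Define
\[
Y(\zeta)=n^{-1/2}\big(|N_0-n\nu(0)|+|N_1-n\nu(1)|\big).
\]
For every fixed $s\ge1$,
\begin{equation}\label{tight}
\mathbf w(Y>s)+\mu(Y>s)+\pi(Y>s)\le C/s^2+C/n.
\end{equation}
Indeed, under $\mathbf w$ the two differences in $Y$ are sums of $n$ independent centered variables of bounded variance. For $\mu$ we use Lemma \ref{stein}\,b). For $\pi$ we apply the same lemma to $\pi(\cdot\,|\,\Omega_K)$, together with Lemmas \ref{size}\,a) and \ref{cond}.

On $\{Y\le s\}$ we have $N_0,N_1\ge cn$. By Stirling's formula, $\sqrt n\,\nu^{\otimes V}(\Omega)\,\vartheta$ lies between $1/C_s$ and $C_s$ on this set. For $s$ large, the set has probability at least $1/2$ under both $\mathbf w$ and $\pi$, by \eqref{tight}. Hence $\sqrt n\,\nu^{\otimes V}(\Omega)$ is bounded above and below, and for every fixed $s\ge1$,
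\begin{equation}\label{equiv}
1/C_s\le\vartheta\le C_s\qquad\text{on }\{Y\le s\}.
\end{equation}

\smallskip
\emph{Step 2: conditioning on $\zeta$.} Let $F(\zeta)=E_\pi[f\,|\,\zeta]$, and set $F=0$ at those $\zeta$ that do not come from $\Omega$. The Bernoulli--Laplace model on $j$ sites, with rate one per edge, has spectral gap $j$, see \cite{DS}. That is,
\[
\Var_\pi(f\,|\,\zeta)\le\frac1{2(N_0+N_1)}E_\pi\Big[\sum_{x:\eta(x)=1}\ \sum_{y:\eta(y)=0}\big(f(\eta^{x,y})-f(\eta)\big)^2\,\Big|\,\zeta\Big].
\]
By \eqref{forms},
\begin{equation}\label{fibre}
E_\pi[\Var_\pi(f\,|\,\zeta);\,Y\le s]\le C\bar D.
\end{equation}
The same expectation over $\{Y>s\}$ is at most $\mu(Y>s)$. Letting $n\to\infty$ and then $s\to\infty$, we get $E_\pi[(f-F)^2]\to0$. It remains to show that $\Var_\pi(F)\to0$.

Write $\nabla_xF(\zeta)=F(\zeta+1_x)-F(\zeta)$. We claim that
\begin{equation}\label{grad}
\sum_xE_{\mathbf w}[(\nabla_xF)^2;\,Y\le s]\le C_s\bar D.
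\end{equation}
Fix $\zeta$ with $Y\le s$ and put $F_x(\zeta)=E_\pi[f\,|\,\zeta,\,\eta(x)\ge1]$. The event $\{\eta(x)\ge1\}$ has conditional probability at least $c$. Sample $\eta$ from $\pi(\cdot\,|\,\zeta,\,\eta(x)\ge1)$, and choose $y\ne x$ uniformly among its singly occupied sites. By symmetry, $\eta^{y,x}$ has law $\pi(\cdot\,|\,\zeta+1_x)$. Hence, by Jensen's inequality,
\[
\big(F(\zeta+1_x)-F_x(\zeta)\big)^2\le\frac CnE_\pi\Big[\sum_yg(\eta(y))\big(f(\eta^{y,x})-f(\eta)\big)^2\,\Big|\,\zeta\Big].
\]
Next, $F_x(\zeta)=F(\zeta)$ if $\zeta(x)\ge1$. If $\zeta(x)=0$, then
\[
F_x(\zeta)-F(\zeta)=\frac{N_0+N_1}{N_1}\Cov_\pi(f,\eta(x)\,|\,\zeta).
\]
The conditional covariance matrix of $(\eta(x))_{x:\zeta(x)=0}$ has norm $N_0N_1/((N_0+N_1)(N_0+N_1-1))\le1$. Therefore $\sum_x(F_x-F)^2\le C\Var_\pi(f\,|\,\zeta)$. Combining these bounds with \eqref{forms}, \eqref{equiv} and \eqref{fibre} proves \eqref{grad}.

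\smallskip
\emph{Step 3: uniform integrability.} Let $\chi=\min\{1,(2-Y/s)^+\}$, so that $|\nabla_x\chi|\le3/(s\sqrt n)$. The gradient
\[
\nabla_x(\chi F)=\chi(\zeta+1_x)\nabla_xF+F\,\nabla_x\chi
\]
vanishes unless $Y\le3s$. On that set, $\sum_x(1+\zeta(x))\le n+N$. Moreover $\nabla_xF=0$ if $\zeta(x)\ge K$, because $\mu$ is supported on $\Omega_K$. By \eqref{equiv}, $E_{\mathbf w}[F^2;Y\le3s]\le C_s$.

Entropy and variance are subadditive under product measures, so both inequalities in \eqref{PLS} tensorize. The second one and \eqref{grad} give
\[
\Ent_{\mathbf w}(\chi^2F^2)\le C\sum_xE_{\mathbf w}\big[(1+\zeta(x))(\nabla_x(\chi F))^2\big]\le C_sK\bar D+C_s\le C_s.
\]
By \eqref{equiv} and $E_\pi[F^2;Y>s]\le\mu(Y>s)$, it follows that for $A\ge2$,
\begin{equation}\label{ui}
E_\pi[F^2;\,F>A]\le C_s/\log A+\mu(Y>s).
\end{equation}

\smallskip
\emph{Step 4: the variance.} Let $F_A=\min\{F,A\}$. The first inequality in \eqref{PLS} and \eqref{grad} give
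\[
\Var_{\mathbf w}(\chi F_A)\le C_s\bar D+CA^2/s^2.
\]
Also $E_{\mathbf w}[(F_A-\chi F_A)^2]\le A^2\mathbf w(Y>s)$. Since $s$ is arbitrary, $\Var_{\mathbf w}(F_A)\to0$. By \eqref{equiv},
\[
\Var_\pi(F_A)\le C_s\Var_{\mathbf w}(F_A)+A^2\pi(Y>s),
\]
and so $\Var_\pi(F_A)\to0$ for every $A$, by \eqref{tight}. Finally, \eqref{ui} and \eqref{tight} show that $\limsup_nE_\pi[(F-F_A)^2]\to0$ as $A\to\infty$. Hence $\Var_\pi(F)\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{fast}}
Set $y_0=\sqrt{n(H(\mu)+1)}$, which is $o(n)$. By Markov's inequality,
\[
\mu(\mu/\pi>e^{y_0})\le(H(\mu)+1)/y_0\longrightarrow0.
\]
Conditioning on the complementary event changes $\mu$ by $o(1)$ in total variation. So we may assume that $\mu/\pi\le2e^{y_0}$.

We now follow the spectral profile argument of Goel, Montenegro and Tetali \cite{GMT}. Let $u_t$ be the density of $\mu P_t$ with respect to $\pi$, and define $y(t)$ by $E_\pi[u_t^2]=4e^{y(t)}$. This function is nonincreasing and $y(0)\le y_0$. The function $v_t=(u_t-e^{y(t)})^+$ is supported on a set of $\pi$-measure at most $e^{-y(t)}$, and
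\[
E_\pi[v_t^2]\ge E_\pi[u_t^2]-2e^{y(t)}=2e^{y(t)}.
\]
Truncation does not increase the Dirichlet form. Applying Lemma \ref{profile} to the probability proportional to $v_t^2\pi$, we get, as long as $y(t)\ge C_1K^2$,
\[
4e^{y(t)}y'(t)=2E_\pi[u_t\mathcal Lu_t]\le2E_\pi[v_t\mathcal Lv_t]\le-4e^{y(t)}\Lambda(y(t)).
\]
Thus $y'\le-\Lambda(y)$, and $y(t_1)\le C_1K^2$ at some time
\[
t_1\le C\big(y_0+K^2\lambda^{-1}\log n\big)=o(n),
\]
where we used \eqref{hyp}. By Jensen's inequality, $H(\mu P_{t_1})\le\log E_\pi[u_{t_1}^2]\le CK^2$.

Since $\frac d{dt}H(\mu P_t)\le-2D(\mu P_t)$, there is $t_2\in[t_1,an]$ with $D(\mu P_{t_2})\le CK^2/(an)$. By \eqref{hyp},
\[
KD(\mu P_{t_2})/\lambda\le CK^3/(a\lambda n)\longrightarrow0.
\]
Lemma \ref{rigid} gives $\|\mu P_{t_2}-\pi\|_{\rm TV}\to0$, and the distance at time $an$ is no larger. \qed

\end{document}
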